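\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\cx{{\mathbb C}}
\def\O{{\mathcal O}}
\def\I{{\mathcal I}}
\def\F{{\mathcal F}}
\def\E{{\mathcal E}}
\def\L{{\mathcal L}}
\def\bM{\overline{\mathcal M}}
\def\q{{\mathfrak q}}
\def\si{\sigma}
\def\b{\beta}
\def\g{\gamma}
\def\ep{\varepsilon}
\def\ch{\operatorname{ch}}
\def\Res{\operatorname{Res}}
\def\Li{\operatorname{Li}_2}
\def\ev{\operatorname{ev}}
\def\SW{\operatorname{SW}}
\def\pt{{\rm pt}}
\def\vir{{\rm vir}}

\title{\bf A mirror formula for Hilbert schemes of points\\ on surfaces with $p_g>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
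\maketitle

\begin{abstract}
Lee and Parker used a holomorphic 2-form to localize the Gromov-Witten invariants of a K\"ahler surface. This paper treats the Hilbert schemes of points on the surface. For every projective surface $S$ with $p_g>0$ and $b_1=0$, and every $n$, we give a closed formula for a big $I$-function of $S^{[n]}$ in terms of the Seiberg-Witten invariants of $S$. The formula determines all genus zero descendant GW invariants of $S^{[n]}$, in all curve classes. Nothing is assumed about the canonical divisor.
\end{abstract}
\vspace{.5cm}

A holomorphic 2-form on a K\"ahler surface $S$ confines the curves that contribute to the GW invariants to a canonical divisor. Lee and Parker \cite{LP1} used this fact to split the invariants into local contributions, and in \cite{LP2} they expressed the contribution of a smooth canonical curve through the Euler class of a real obstruction bundle. Kiem and Li \cite{KL} found the algebraic form of the localization. The aim of this work was to make GW theory computable in the presence of a 2-form.

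The 2-form induces one on the Hilbert scheme of points $S^{[n]}$, and there the problem is harder. A rational curve in $S^{[n]}$ sweeps out a curve in $S$, of any genus, together with a pencil on it. The quantum cohomology of $S^{[n]}$ therefore mixes the higher genus theory of $S$ with Brill-Noether theory. It has been studied in depth for $\cx^2$ \cite{OP} and for the $A_n$ surfaces \cite{MO}. When $p_g>0$, the known results are of three kinds. The classes contracted by the Hilbert-Chow map are treated by Li and Li \cite{LL} and by Nesterov \cite{N2}. For elliptic surfaces, Oberdieck and Pixton \cite{OPi} computed quantum multiplication by divisors. For surfaces of general type, Hu, Li and Qin \cite{HLQ} used the 2-form to restrict the possible curve classes, and computed one invariant in a non-contracted class, with $n=2$ and $K^2=1$. This paper determines the whole genus zero theory.

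\medskip

Throughout, $S$ is a smooth projective surface with $p_g>0$ and $b_1=0$, $K$ is its canonical class, and $M=S^{[n]}$. Let $\I$ be the universal ideal sheaf on $S\times M$. The classes
$$
\ch_j(\g)=\int_S\g\,\ch_j(\I),\qquad \g\in H^*(S;\Q),\quad j\ge2,
$$
generate the ring $H^*(M;\Q)$ \cite{LQW}. We record a curve class by the monomial $q^\b p^m$, where $\b\cdot\g$ is the degree of the divisor $D_\g=-\ch_2(\g)$ and $m\in\frac12\mathbb Z$ is the degree of $-\ch_3(1)=c_1(\O^{[n]})+\frac12D_K$. The genus zero invariants are encoded in Givental's cone $\L$, whose definition is recalled in Section~1.

Let $t=\sum_j\ch_j(t_j)$, with formal parameters $t_j\in H^*(S)$. For $\g\in H^2(S)$ put
\begin{align*}
Y(\si)&=\si\exp\Big(-\sum_{j\ge2}(j-1)!\,\ch_j(\pt)\,\si^{-j}\Big),\qquad
f(\si)=\frac1z\sum_{j\ge2}\frac{\si^{j-2}}{(j-2)!}\int_S\pt\cdot t_j,\\
\Psi_\g(\si)&=\sum_{j\ge2}\Big((j-2)!\,\ch_j(\g)\,\si^{1-j}+\frac{\si^{j-1}}{(j-1)!\,z}\int_S\g\, t_j\Big).
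\end{align*}
Write $\nabla_kg(\si)=g(\si-kz)-g(\si)$. For each $k\ge1$ consider the function
\begin{equation}\label{uk}
u_k(\si)=(-p)^k\,\frac{Y(\si-kz)}{Y(\si)}\,e^{\nabla_kf(\si)}.
\end{equation}
Modulo nilpotent elements and the $t_j$, the equation $u_k(\si)=1$ has the single simple root $kz/(1-(-p)^{-k})$. It therefore has a unique root $\si_k$ lifting this one. Take $p$ small, let $\Gamma_k$ be the circle $|\si|=|z||p|^{k-1/3}$, and include the factor $1/2\pi i$ in all contour integrals. Set
\begin{gather*}
R_l(x)=\exp\oint_{\Gamma_l}\frac{\log(1-u_l(\si))}{x-\si}\,d\si,\qquad
\omega_k(\si)=\tfrac12\nabla_kf'(\si)+\sum_{j=1}^k\frac{Y'}{Y}(\si-jz),\\
V_{kl}(s)=\frac1{(s+kz)^2}+\frac1{(s-lz)^2}-\frac1{s^2}-\frac1{(s+(k-l)z)^2}.
\end{gather*}
The formula has three ingredients:
\begin{align}
C_{kl}&=\frac{(\si_k-\si_l-kz)(\si_k-\si_l+lz)}{(\si_k-\si_l)(\si_k-\si_l-(k-l)z)},\label{Ckl}\\[1mm]
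A_k&=kz\,p^{k/2}\,u_k'(\si_k)\,e^{\frac12\nabla_kf(\si_k)}\prod_{j=1}^kY(\si_k-jz)\prod_{l\ge1}\frac{R_l(\si_k)\,R_l(\si_k+(l-k)z)}{R_l(\si_k-kz)\,R_l(\si_k+lz)},\label{Ak}\\[1mm]
\Phi&=\sum_k\oint_{\Gamma_k}\log(1-u_k)\,\big(\nabla_k\Psi_K'+K^2\omega_k\big)\,d\si\notag\\
&\qquad+\frac{K^2}2\sum_{k,l}\oint_{\Gamma_k}\oint_{\Gamma_l}\log(1-u_k(\si))\log(1-u_l(\tau))\,V_{kl}(\tau-\si)\,d\tau\,d\si.\label{Phi}
\end{align}
When $k=l$ the second circle is shrunk slightly. Each term is expanded as a Laurent series in $p^{1/2}$, and the infinite sums and products converge $p$-adically. A divisor class $\b$ is {\em basic} if its Seiberg-Witten invariant $\SW(\b)$ is nonzero.

\bigskip

\noindent{\bf Main Theorem.} {\em Let $S$ be a smooth projective surface with $p_g>0$ and $b_1=0$, and let $n\ge1$. Put
\begin{equation}\label{main}
I(t)=e^{t/z+\Phi}\sum_{\b_1,\b_2,\dots}\ \prod_{k}\SW(\b_k)\,q^{k\b_k}\,e^{\nabla_k\Psi_{\b_k}(\si_k)}\,A_k^{K\cdot\b_k}\ \prod_{k<l}C_{kl}^{\,\b_k\cdot\b_l},
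\end{equation}
where the sum is over sequences of basic classes with finitely many nonzero terms. Then $zI(t)$ lies on the Givental cone of $S^{[n]}$, and this family determines the cone. In particular it determines all genus zero descendant GW invariants of $S^{[n]}$.}

\bigskip

As with other mirror theorems, individual invariants are read off by Birkhoff factorization. For minimal elliptic surfaces, with or without multiple fibers, (\ref{main}) is an infinite product. For minimal surfaces of general type it is a sum over strict partitions, and the genus zero theory of $S^{[n]}$ depends only on $K^2$ and $\chi(\O_S)$. For these surfaces every higher genus invariant with $K\cdot\b\ne0$ vanishes when $n\geq 2$, so the theorem gives those classes in all genera. Section~6 proves these statements and computes the invariants of $S^{[2]}$ left open in \cite{HLQ}.

The difficulty pointed out in \cite{LP2} is that a real Euler class is out of reach of the Grothendieck-Riemann-Roch theorem. We avoid it by passing to ideal sheaves on $S\times\P^1$. A torus-fixed ideal sheaf is a flag of ideal sheaves on $S$, and the 2-form enters through the following fact.

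\medskip
\noindent{\bf Layer Property:} {\em Each step of the flag contributes a Seiberg-Witten invariant times a top Chern class, and this Chern class is a vertex operator built from Nakajima operators of divisor classes.}
\medskip

\noindent A Nakajima operator creates or removes a cluster of points. Here each cluster carries a divisor class, two clusters interact only along the diagonal of $S\times S$, and a product of three divisor classes on a surface is zero. This gives a second fact.

\medskip
\noindent{\bf Pairing Property:} {\em Each cluster interacts with at most one other cluster.}
\medskip

\noindent The sum over all flags is therefore the exponential of single and double residues.

Section~1 places the $I$-function on the cone. It rests on the wall-crossing theorem of Zhou \cite{Z} and Nesterov \cite{N1}. We need that theorem with one extra insertion, and this is the only place where we use the proof of a published result rather than its statement. Section~2 derives the Layer Property from results of Gholampour and Thomas \cite{GT} and of Carlsson and Okounkov \cite{CO}. Section~3 proves a residue formula for the Nakajima operators, Section~4 sums over the clusters, and Section~5 evaluates the residues.

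Several ideas come from earlier work. Flags of ideal sheaves were used in this way in Vafa-Witten theory \cite{GSY,GT,La}. Kool and Thomas \cite{KT} found that only strict partitions contribute to the stable pairs theory of the total space of $K$, and computed the partitions of length one. Iterated residue descriptions of Nakajima operators are due to Negu\c t \cite{Ne}. The dilogarithm in Section~4 is the one found by Nekrasov and Shatashvili \cite{NS}, and the change of contour in Section~5 resembles the method of Dorey and Tateo \cite{DT}.

\section{Quasimaps with a descendant insertion}

Givental's cone $\L$ consists of the points
\begin{equation}\label{cone}
J(a)=z+a(-z)+\sum_{N,\b,m}\frac{q^\b p^m}{N!}\,\ev_{0*}\Big(\frac{\prod_{i=1}^N\ev_i^*a(\psi_i)}{z-\psi_0}\cap[\bM_{0,N+1}(M,\b,m)]^{\vir}\Big),
\end{equation}
where $a(\psi)$ is a formal parameter in $H^*(M)[\psi]$. Its tangent spaces $T$ are Lagrangian, they satisfy $zT\subset T$, and $\L$ is the union of the spaces $zT$ \cite{G}.

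A {\em quasimap} from a curve $C$ to $M$ is the ideal sheaf $\F$ of a subscheme of $S\times C$ of dimension at most one, which is a flat family of length $n$ subschemes outside finitely many smooth unmarked points of $C$. In this section $t$ may be any polynomial in the symbols $\ch_j(\g)$, with formal coefficients. Using $\F$ in place of $\I$ gives a class $t(\F)$ on $C$. In particular a quasimap has a degree $(\b,m)$.

Let $\cx^*$ act on $\P^1$ with tangent weight $z$ at $0$. Let $F_{\b,m}$ be the fixed locus in the space of quasimaps from $\P^1$ that have degree $(\b,m)$ and are maps near $\infty$. The obstruction theory is the trace-free part of $R{\rm Hom}(\F,\F)$. Following \cite{CFK}, define
\begin{equation}\label{defI}
I(t)=\sum_{\b,m}q^\b p^m\,\ev_{\infty*}\Big(\frac{e^{t(\F_0)/z}}{e(N^{\vir})}\cap[F_{\b,m}]^{\vir}\Big),
\end{equation}
where $\F_0$ is the restriction to $S\times\{0\}$. Sections~2 to 5 show that (\ref{defI}) equals (\ref{main}) when $t$ is linear.

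\begin{prop}\label{oncone}
The point $zI(t)$ lies on $\L$.
\end{prop}

\begin{proof}
For $t=0$ this is the genus zero wall-crossing theorem of \cite{N1}, which extends \cite{Z} to moduli of sheaves. Put $\mu(z)=[zI(0)-z]_+$. The theorem has two parts. Crossing a wall between two notions of $\epsilon$-stability adds markings with insertion $\mu(-\psi)$. At the last wall of a given degree, the one-pointed invariants with insertion $1/z(z-\psi)$ give the terms of $I(0)$ of order $z^{-2}$ and lower. Together these say that $zI(0)=J(a)$ with $a(\psi)=\mu(-\psi)$.

For a family $\pi:\mathcal C\to B$ of quasimaps, put $\kappa=\pi_*t(\F)$. This class has three properties.
\begin{enumerate}
\item[(i)] It commutes with base change, and it is equivariant for any group acting on the family.
\item[(ii)] If $\mathcal C$ is glued from several families along sections, then $\kappa$ is the sum of their classes.
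\item[(iii)] If $\mathcal C$ is a $\P^1$-bundle carrying $\cx^*$-fixed quasimaps, then $\kappa=(t(\F_0)-t(\F_\infty))/c_1(T_0)$, by localization on the fibers.
\end{enumerate}
Both parts of the theorem are proved by integrating over a master space and applying virtual localization \cite[\S\S6--7]{Z}. The master space carries a family of quasimaps, so by (i) we can multiply the integrand by $e^\kappa$. This does not affect the fixed loci, their virtual classes or their normal bundles. The fixed loci are the spaces on the two sides of the wall, up to a modification that leaves the quasimaps unchanged, and loci where $\cx^*$-fixed rational tails are attached to a quasimap. The latter are evaluated by restricting to boundary divisors along which further tails are attached. By (ii), $e^\kappa$ restricts on each of these spaces to the product of the classes $e^\kappa$ of the pieces. By (iii), a fixed tail now contributes a coefficient of $e^{-t/z}I(t)$ instead of the corresponding coefficient of $I(0)$, evaluated at the same weight $c_1(T_0)$. The remaining steps treat these coefficients as arbitrary Laurent polynomials in $z$. Hence $ze^{-t/z}I(t)$ lies on the cone $\L_1$, where $\L_s$ is defined by (\ref{cone}) with the virtual classes multiplied by $e^{s\kappa}$.

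It remains to see that $\L_s=e^{-st/z}\L$. This is the simplest case of the argument of Coates and Givental \cite{CG}. For stable maps the universal curve is the space with one more marking. Comparing $\psi$ classes under the forgetful map shows that the functions $J_s$ defining $\L_s$ satisfy
$$
\partial_sJ_s=\partial_vJ_s-\frac tz\,J_s,\qquad v(\psi)=t-t\,\frac{a(\psi)-a(0)}{\psi}.
$$
So $e^{st/z}J_s(a)$ is constant when $a$ flows along $-v$, as required.
\end{proof}

\begin{lemma}\label{determines}
The values of $I(t)$ for linear $t$ determine $\L$.
\end{lemma}

\begin{proof}
Applying $z\partial$ in a component of $t_j$ inserts the corresponding class $\ch_j(\g)$ in (\ref{defI}). So for any polynomial $P$ we have $I(t+P)=\exp(P(z\partial)/z)\,I(t)$. Choose polynomials $P_i$ that give a basis of $H^*(M)$, and put $P=\sum s_iP_i$. Modulo the Novikov variables $I(P)=e^{P/z}$. Hence the derivatives $\partial I/\partial s_i$ generate the tangent space $T_s$ of $\L$ at $zI(P)$ as a module over polynomials in $z$, and the spaces $zT_s$ sweep out $\L$.
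\end{proof}

\section{The fixed loci}

From now on $t$ is linear. Put $\varphi(\si)=\sum t_j\si^j/j!$. For a $K$-theory class $V$ and a power series $g$, let $g(V)=\sum g^{(j)}(0)\ch_j(V)$ be the sum of $g$ over the Chern roots of $V$. Then $t(\F)=\int_S\varphi(\F)$.

Over the affine line with coordinate $x$, a fixed quasimap is $\bigoplus_{k\ge0}E_kx^k$ for a flag of nonzero ideal sheaves
$$
E_0\subset E_1\subset\dots\subset E_r=E_{r+1}=\cdots,\qquad E_r\in M.
$$
Write $E_k=I_k\otimes\O(-\bar\b_k)$, where $I_k$ has colength $n_k$ and $\bar\b_k=\b_{k+1}+\dots+\b_r$ with each $\b_k$ effective or zero. We call $G_k=E_k/E_{k-1}$ the $k$-th {\em layer}. With $w=e^z$ we have
\begin{equation}\label{F0}
\F_0=E_r-\sum_k(1-w^{-k})\,G_k,\qquad \b=\sum_kk\b_k,\qquad m=\sum_kk\int_S\ch_2(G_k).
\end{equation}
Let $\chi(\cdot,\cdot)$ be the class of $R{\rm Hom}$ along $S$. By localization on $\P^1$, the virtual tangent space is $T_M+(\chi(E_r,E_r)-\chi(\F_0,\F_0))/(1-w^{-1})$. Substituting (\ref{F0}) gives
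\begin{equation}\label{tangent}
T_M+\sum_k\Big([k]^-\chi(E_r,G_k)-[k]^+\chi(G_k,E_r)\Big)+\sum_{k,l}P_{kl}\,\chi(G_k,G_l),
\end{equation}
where
$$
[k]^-=1+w^{-1}+\dots+w^{1-k},\qquad [k]^+=w+\dots+w^k,\qquad P_{kl}=[k]^+(1-w^{-l}).
$$
The class $N^{\vir}$ is the part of nonzero weight. We will use the identity
\begin{equation}\label{Psym}
P_{kl}(w)+P_{lk}(w^{-1})=w^k+w^{-l}-1-w^{k-l}.
\end{equation}

The weight zero part of (\ref{tangent}) is $T_M+\sum_k\chi(E_{k-1},G_k)$. This is the virtual tangent bundle of the nested Hilbert scheme of such flags \cite{GSY}. A virtual class depends only on the scheme and on this $K$-theory class \cite{S}, so the following known results apply.

First, the nested Hilbert scheme embeds in $\prod S^{[n_k]}\times\prod|\b_k|$. Its virtual class pushes forward to
\begin{equation}\label{GTformula}
\prod_k\SW(\b_k)\;c_{n_{k-1}+n_k}\big(\chi(\O(\b_k))-\chi(\I_{k-1},\I_k\otimes\O(\b_k))\big)
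\end{equation}
on $\prod S^{[n_k]}$, times a point of $\prod|\b_k|$ \cite{GT,La}. Here $\SW(\b)$ is the degree of the virtual class of $|\b|$. Because $p_g>0$, that class vanishes unless its dimension is zero \cite{DKO,CK}. So every basic class satisfies
\begin{equation}\label{simple}
\b\cdot(K-\b)=0.
\end{equation}
Also $\SW(0)=1$ and $\SW(K)=(-1)^{\chi(\O_S)}$.

Second, let $\q_a(\g)$, $a\geq1$, be the Nakajima creation operators in Lehn's normalization \cite{Le}, and let $\q_a^\dagger(\g)$ be the transposed correspondences. By \cite{CO}, the Chern class in (\ref{GTformula}), viewed as a correspondence from $S^{[n_{k-1}]}$ to $S^{[n_k]}$, is a block of the operator $W_{\b_k}$, where
\begin{equation}\label{W}
W_\b=\exp\Big(\sum_a\frac{(-1)^{a-1}}a\,\q_a(\b)\Big)\exp\Big(-\sum_a\frac1a\,\q_a^\dagger(K-\b)\Big).
\end{equation}
(The signs in this normalization are fixed by the cases $n_{k-1}=0$ and $n_k=0$. These are Lehn's formula for the top Chern class of a tautological bundle and its Serre dual.)

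\medskip

Fix basic classes $\b_1,\dots,\b_r$. The flags of length $r$ with these classes contribute
\begin{equation}\label{defZ}
\prod_k\SW(\b_k)\,q^{k\b_k}\cdot Z
\end{equation}
to $I(t)$. Here $Z$ is obtained by pushing $p^m e^{t(\F_0)/z}/e(N^{\vir})$ forward to $M$ by $W_{\b_1},\dots,W_{\b_r}$ in turn, and summing over $n_0,\dots,n_{r-1}$. For fixed classes, $m$ equals $\sum_k(n_k-n)$ plus a constant, and $n_{k-1}\ge n_k$ whenever $\b_k=0$. So the full contribution of a sequence $\b_1,\b_2,\dots$ is the $p$-adic limit of (\ref{defZ}) as $r\to\infty$.

\section{A residue formula for the Nakajima operators}

Let $\I$ now denote the universal ideal sheaf over any $S^{[m]}$, with the convention that $H^*(S^{[m]})=0$ for $m<0$. Put $\hat Y(\si)=\sum(-1)^ic_i(\I)\si^{1-i}$. This is the product of $\si-y$ over the Chern roots $y$ of $\I$. Let $\O_x$ be the structure sheaf of the diagonal, viewed as a family over $x\in S$, and let $\Delta$ be the class of the diagonal. We write $\Res$ for the coefficient of $\si^{-1}$. We write $g_-$ for the part of a series $g$ with negative exponents, and $g_+=g-g_-$.

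The scheme $S^{[m,m+1]}$ is the projectivization of $\I$ over $S\times S^{[m]}$. It is also the projectivization of ${\mathcal E}xt^1(\I,K)$ over $S\times S^{[m+1]}$. In both cases a two-term resolution presents it as a regular zero locus in a projective bundle \cite{EGL,Ne}. On it $\I_{m+1}=\I_m-\O_xe^\si$, where $\si$ is the first Chern class of the tautological line bundle. The projective bundle formula then gives, for each polynomial $P(\I)$ in the classes $\ch_j(\g)$,
\begin{equation}\label{hecke}
\begin{split}
\q_1^\dagger(\g)P&=\Res\int_S\g\,\hat Y(\si)^{-1}\,P(\I-\O_xe^\si),\\
\q_1(\g)P&=\Res\int_S\g\,\hat Y(\si+K)\,P(\I+\O_xe^\si).
\end{split}
\end{equation}
These hold for all $m\in\mathbb Z$, since $\hat Y=\si$ on $S^{[0]}$. Multiplying the integrands by $\si$ gives the operator $\q_1'(\g)=[c_1(\O^{[\bullet]}),\q_1(\g)]$ and its transpose. Lehn \cite{Le} proved that
\begin{equation}\label{lehn}
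[\q_1'(1),\q_a(\g)]=-a\,\q_{a+1}(\g).
\end{equation}

When two of the operators (\ref{hecke}) are composed, the second changes the factor $\hat Y$ of the first. Since $\ch(\O_x)=\Delta(1+K/2+\cdots)$, replacing $\I$ by $\I\mp\O_xe^\tau$ multiplies $\hat Y(\si)$ by
\begin{equation}\label{zeta}
1\pm\Delta\,(s^{-2}+Ks^{-3}),\qquad s=\si-\tau,
\end{equation}
modulo $\Delta\cdot H^4(S)$. This is expanded in the region $|\si|>|\tau|$. Thus an operator that acts earlier has the larger contour.

For series $g=\sum g_i\si^i$ and $h=\sum h_i\si^i$ define
$$
B_0(g,h)=\Res g'h_-=\sum_{i>0}i\,g_ih_{-i}.
$$
If $g$ and $h$ are both functions of one series $u$, then $\Res g'h=0$, so $B_0(g,h)=B_0(h,g)$. Put
$$
Q_a^\kappa[u]=\frac1a\Res u^a+\frac{a\kappa}2\sum_{b+c=a}\frac{B_0(u^b,u^c)}{bc},\qquad b,c\ge1.
$$
By polarization, $Q_a^\kappa$ is a linear functional on symmetric series in $\si_1,\dots,\si_a$, with value $Q_a^\kappa[u]$ on $u(\si_1)\cdots u(\si_a)$. It is unchanged by a common nilpotent translation of the variables, and
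\begin{equation}\label{sumQ}
\sum_a\frac1a\,Q_a^\kappa[u]=\Res\Li(u)+\frac\kappa2\,B_0\big(\log(1-u),\log(1-u)\big).
\end{equation}

\begin{lemma}\label{nakajima}
For $\g\in H^2(S)$,
\begin{align*}
\q_a^\dagger(\g)P&=\int_S\g\;Q_a^{K}\Big(\prod_i\hat Y(\si_i)^{-1}\cdot P\big(\I-\textstyle\sum_i\O_xe^{\si_i}\big)\Big),\\
(-1)^{a-1}\q_a(\g)P&=\int_S\g\;Q_a^{-K}\Big(\prod_i\hat Y(\si_i+K)\cdot P\big(\I+\textstyle\sum_i\O_xe^{\si_i}\big)\Big).
\end{align*}
\end{lemma}

\begin{proof}
The case $a=1$ is (\ref{hecke}). By (\ref{lehn}), $a\,\q_{a+1}^\dagger(\g)=[\q_1'^\dagger(1),\q_a^\dagger(\g)]$. Compute both compositions by induction, using the variable $\tau$ for $\q_1'^\dagger$. The terms without a factor $\Delta$ from (\ref{zeta}) cancel, and $\g$ kills $\Delta\cdot H^4(S)$. What remains is a sum of terms in which $\tau$ is coupled to a single $\si_i$ and all points coincide. By polarization we may test on products $u(\tau)\prod u(\si_i)$. Put $v=\si u$. The residue in $\tau$ replaces one factor $u$ by $u$ times
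$$
\big(v_+'+\tfrac K2v_+''\big)-\big(-v_-'+\tfrac K2v_-''\big)=v'+\tfrac K2(v_+''-v_-''),
$$
where the two brackets come from $\tau$ outside and $\tau$ inside. So we must show that the derivative of $Q_a^K[u]$ in the direction $u\big(v'+\frac K2(v''_+-v''_-)\big)$ is $aQ_{a+1}^K[u]$, modulo $K^2$.

The term without $K$ is $\Res u^av'=\frac a{a+1}\Res u^{a+1}$, as required. For the term with $K$, let $\bar B$ be the symmetrization of $B_0$. Note that $u^{b-1}v'=(\si\partial+b)u^b/b$ and that $\frac12\Res u^a(v_+''-v_-'')=\bar B(v',u^a)$. The coefficient of $K$ is therefore
$$
\bar B(v',u^a)+a\sum_{\substack{b+c=a+1\\ b\ge2}}\frac{\bar B((\si\partial+b)u^b,u^c)}{bc}
\;=\;a\sum_{b+c=a+1}\frac{\bar B((\si\partial+b)u^b,u^c)}{bc}.
$$
The operator $\si\partial$ is skew for $\bar B$, so its contribution vanishes. Symmetrizing the rest in $b$ and $c$ gives the coefficient of $K$ in $aQ^K_{a+1}[u]$.

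For $\q_a$, the coupling $1-\Delta(s^{-2}+Ks^{-3})$ is replaced by $1-\Delta(s^{-2}-Ks^{-3})$, and (\ref{lehn}) contributes a sign at each step. The same computation applies with $-K$ in place of $K$.
\end{proof}

\section{Summing over the clusters}

We now compute the series $Z$ of (\ref{defZ}). Work modulo a power of the parameters $t_j$, so that all coefficients lie in a finite-dimensional local algebra. Take $z\neq 0$ and small $p\neq0$ to be complex numbers. Put $\Gamma_k^+=\Gamma_k$, and let $\Gamma_k^-$ be the circle $|\si|=|z||p|^{k+1/3}$. The circles $\Gamma_1^+,\Gamma_1^-,\Gamma_2^+,\dots$ are nested in this order. Modulo nilpotents, $|u_k|<1$ on $\Gamma_k^+$ and $|u_k|>1$ on $\Gamma_k^-$. Define Laurent series on these two circles by
$$
\ell_k^+=\log(1-u_k),\qquad\ell_k^-=\log(1-u_k^{-1}).
$$
We also use the notation
$$
\g_k=K-\b_k,\qquad U_k=Yu_k,\qquad h_k'=u_k'/u_k,\qquad\eta_j(\si)=\frac{Y'}Y(\si-jz).
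$$
The function $U_k$ is holomorphic and invertible near $\si=0$. For $g$ holomorphic near $0$, let $\langle g\rangle=\Res g\,\eta_0$ be the sum of $g$ over the Chern roots of $\I|_{\pt\times M}$. Put
$$
\Theta_j=\exp\langle\log Y(\si+jz)\rangle\quad(j\ne0),\qquad
\bar U_k=\exp\langle\log U_k\rangle=(-p)^k\,\Theta_{-k}\,e^{\langle\nabla_kf\rangle}.
$$
Here $\Theta_j$ is the product of $y-y'+jz$ over pairs of Chern roots. Since $\I$ has rank one, $\Theta_{-j}=-\Theta_j$.

For $j\ne0$ let $B_j(g,h)=\Res g'(\si)\,h_-(\si-jz)=B_{-j}(h,g)$. The double integral of $g(\si)h(\tau)V_{kl}(\tau-\si)$, with $\si$ on the outer circle, is
$$
V_{kl}(g,h)=(B_k+B_{-l}-B_0-B_{k-l})(g,h)\qquad(k\le l).
$$
Finally, define two series with coefficients in $H^2(S)$:
\begin{align*}
\ell_k&=\g_k\ell_k^++\b_k\ell_k^-,\\
\ep_k&=K\omega_k+\sum_l\b_l\,(\eta_k+\eta_{-l}-\eta_0-\eta_{k-l})-\sum_{l<k}\b_l\,h_l'.
\end{align*}
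Products of two such series are taken with the intersection form.

\begin{prop}\label{cluster}
We have $Z=e^{t/z}Z_0\exp(Z_1+Z_2)$, where
\begin{align*}
Z_0&=\prod_k\Big(p^{-k/2}e^{-\frac12\langle\nabla_kf\rangle}\,\Theta_1\cdots\Theta_k\Big)^{\b_k^2}\prod_{k<l}\Big(\frac{\Theta_{-k}\,\Theta_l}{\bar U_k\,\Theta_{l-k}}\Big)^{\b_k\cdot\b_l},\\
Z_1&=\sum_k\Res\big(\ell_k^+\,\nabla_k\Psi_{\g_k}'+\ell_k^-\,\nabla_k\Psi_{\b_k}'-h_k'\,\nabla_k\Psi_{\b_k}\big),\\
Z_2&=\sum_k\Res\ell_k\cdot\ep_k+\frac12\sum_kV_{kk}(\ell_k,\ell_k)+\sum_{k<l}V_{kl}(\ell_k,\ell_l).
\end{align*}
\end{prop}

\begin{proof}
By Grothendieck-Riemann-Roch, the integrand is a series in the Chern characters of the sheaves $\I_k$. Expand each $W_{\b_k}$ by (\ref{W}) and apply Lemma~\ref{nakajima}. An operator $\q_a^\dagger(\g_k)$ produces a {\em cluster} of $a$ {\em particles} of sign $+$ in layer $k$, all at one point $x\in S$. An operator $\q_a(\b_k)$ produces a cluster of sign $-$. A particle of sign $\pm$ in layer $k$ adds $\mp\O_xe^\si$ to each $\I_i$ with $i<k$. We integrate its variable over $\Gamma_k^\pm$; this respects the order in which the operators act.

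The class (\ref{tangent}) is quadratic in the $G_k$, and the insertion is linear. Hence the integrand is a product of a factor with no particles, one factor for each particle, and one factor for each pair of particles. Every cluster carries a divisor class, so we may work modulo $H^4(S)$ at its point.

\medskip
\noindent{\bf Step 1: the factor with no particles.} Here $G_k=\I\otimes c_k$ with
$$
c_k=e^{-\bar\b_k}-e^{-\bar\b_{k-1}}=\b_k-\b_k(\bar\b_k+\tfrac12\b_k).
$$
By (\ref{F0}), the insertion and the power of $p$ give $e^{t/z}$ times
\begin{equation}\label{ins}
\prod_k\big(p^ke^{\langle\nabla_kf\rangle}\big)^{-\b_k\cdot(\bar\b_k+\b_k/2)}\,\exp\Big(\frac1z\int_S\b_k\,(\nabla_k\varphi')(\I)\Big).
\end{equation}
The class (\ref{tangent}) is $T_M+\chi(\E\otimes\lambda)$, where $\E=\I^\vee\otimes\I$ and
$$
\lambda=\sum_k([k]^-c_k-[k]^+c_k^\vee)+\sum_{k,l}P_{kl}\,c_k^\vee c_l=\sum_j\lambda_jw^j.
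$$
Let $g_j(s)$ be the antiderivative of $\log(1+s/jz)$ that vanishes at $0$. By Grothendieck-Riemann-Roch, the part of weight $j\ne0$ has Euler class $\Theta_j^{\chi(\lambda_j)}\exp\int_S\ch_1(\lambda_j)\,g_j(\E)$. Using (\ref{simple}) we find
\begin{gather*}
\ch_1(\lambda)=\sum_k\b_k([k]^-+[k]^+),\\
-\chi(\lambda)=\sum_k\b_k^2\,[k]^++\sum_{k<l}\b_k\cdot\b_l\sum_{j=l-k+1}^l(w^j-w^{1-j}).
\end{gather*}
The powers of the $\Theta_j$ and the first factor of (\ref{ins}) multiply to $Z_0$.

Since $\E$ is self-dual, $g_{-j}(\E)=-g_j(\E)$. So the remaining factors are the exponentials of
$$
\int_S\b_k\Big(g_{-k}(\E)+\frac1z(\nabla_k\varphi')(\I)\Big).
$$
Only the $H^2(S)$ component of the bracket contributes, and it may be taken from $\varphi$, from $\I^\vee$, or from $\I$. Put $\psi=\nabla_k\Psi_{\b_k}$. The first two choices give $\langle\psi_+\rangle$. The third gives $\sum_j\ch_j(\b_k)(\log U_k)^{(j-1)}(0)=-\Res\psi_-U_k'/U_k$. Since $h_k'=U_k'/U_k-\eta_0$, their sum is $-\Res h_k'\psi$. This is the last term of $Z_1$.

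\medskip
\noindent{\bf Step 2: one particle.} Let $\hat u_k$ be given by (\ref{uk}) with $\hat Y$ and $\hat f=\varphi''/z$ in place of $Y$ and $f$. It restricts to $u_k$ on $\pt\times M$, and $\int_S\g\log\hat u_k=\nabla_k\Psi_\g'$ for $\g\in H^2(S)$.

Consider a particle of sign $+$ in layer $k$, and write its variable as $\si+\bar\b_{k-1}$. It adds $\O_xe^\si$ to $G_k$, and it adds $-\b_i\,\partial_\si(\O_xe^\si)$ to each $G_i$ with $i<k$. It has the following factors.
\begin{enumerate}
\item[(a)] Lemma~\ref{nakajima} gives $\hat Y(\si+\bar\b_{k-1})^{-1}=\hat Y^{-1}(1-\bar\b_{k-1}\eta_0)$.
\item[(b)] The terms of $N^{\vir}$ linear in $G_k$, the insertion, and the power of $p$ give
$$
(-p)^k\,\frac{\prod_{j=1}^k\hat Y(\si+K-jz)}{\prod_{j=1}^{k-1}\hat Y(\si-jz)}\,e^{\nabla_k\hat f(\si+K/2)}=\hat Y\hat u_k\,(1+K\omega_k).
$$
\item[(c)] The same terms for $G_i$, $i<k$, give $1-\b_iU_i'/U_i=1-\b_i(h_i'+\eta_0)$.
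\item[(d)] The classes $w^j\chi(\O_xe^\si,\I\otimes c_l)$ and $w^{-j}\chi(\I\otimes c_l,\O_xe^\si)$ both have Euler class $1-\b_l\eta_j$. By (\ref{Psym}), the quadratic terms of $N^{\vir}$ give $1+\b_l(\eta_k+\eta_{-l}-\eta_{k-l})$ for each $l\neq k$, and $1+\b_k(\eta_k+\eta_{-k})$ for $l=k$.
\end{enumerate}
The product is $\hat u_k(1+\ep_k+\b_k\eta_0)$. For sign $-$, the factors (b), (c), (d) are inverted and (a) becomes $\hat Y(\si+\bar\b_{k-1}+K)$. The product is then the inverse of $\hat u_k(1+\ep_k-\g_k\eta_0)$. The cluster carries $\g_k$ in the first case and $\b_k$ in the second. By (\ref{simple}), the extra multiples of $\eta_0$ therefore drop out.

Particles in the same cluster do not interact, because $\Delta$ restricts to $c_2(S)$ on the diagonal. Put $\tilde u_k=\hat u_k(1+\ep_k)$. By (\ref{W}) and (\ref{sumQ}), the single clusters in layer $k$ add up to
$$
-\Res\int_S\g_k\Li(\tilde u_k)+\Res\int_S\b_k\Li(\tilde u_k^{-1})-\frac{K\cdot\g_k}2B_0(\ell_k^+,\ell_k^+)-\frac{K\cdot\b_k}2B_0(\ell_k^-,\ell_k^-).
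$$
Expand the dilogarithms to first order about $u_k$, and use $K\cdot\g_k=\g_k^2$ and $K\cdot\b_k=\b_k^2$. The result is the first two terms of $Z_1$ plus
\begin{equation}\label{onebody}
\Res\ell_k\cdot\ep_k-\tfrac12B_0(\ell_k,\ell_k).
\end{equation}

\medskip
\noindent{\bf Step 3: pairs.} The class $w^j\chi(\O_xe^\si,\O_{x'}e^\tau)$ has Euler class $1-\Delta(\tau-\si+jz)^{-2}$, up to terms killed by the two divisor classes. Take particles of signs $e,e'$ in different clusters, in layers $k$ and $l$. By (\ref{Psym}) and (\ref{zeta}), their joint factor is $1+ee'\Delta V$, where
$$
V=V_{kl}(\tau-\si)\ \text{ if }k\ne l,\qquad V=V_{kk}(\tau-\si)+(\tau-\si)^{-2}\ \text{ if }k=l.
$$
For divisor classes $\g,\g'$, the class $\g(x)\g'(x')\Delta$ has top degree on $S\times S$. So it kills every other factor of positive degree at $x$ or $x'$. In particular each cluster is coupled to at most one other, which is the Pairing Property. By the exponential formula, the sum over all collections of clusters is the exponential of the sum over single clusters and coupled pairs. All these sums converge absolutely, since $u_k^{\pm a}$ decays geometrically on $\Gamma_k^\pm$.

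In a coupled pair, a cluster of size $a$ and sign $+$ has weight $-\g_ku_k^a/a^2$, and the coupling multiplies this by $a$. For sign $-$ the weight is $\b_ku_k^{-a}/a^2$, and it is multiplied by $-a$. Summing over $a$ and the sign gives $\ell_k$. Hence the coupled pairs contribute
$$
\frac12\sum_k(V_{kk}+B_0)(\ell_k,\ell_k)+\sum_{k<l}V_{kl}(\ell_k,\ell_l).
$$
Adding (\ref{onebody}) gives $Z_2$.
\end{proof}

\section{The proof of the Main Theorem}

By Proposition~\ref{oncone} and Lemma~\ref{determines}, it remains to show that Proposition~\ref{cluster} gives (\ref{main}). Write
$$
\ell_k=K\ell_k^++\b_kd_k,\qquad d_k=\ell_k^--\ell_k^+.
$$
The terms of $Z_1+Z_2$ that involve no $\b_k$ are exactly $\Phi$, with the sums cut off at $r$. The other terms come from moving the contour across $\si_k$, the only zero of $1-u_k$ between $\Gamma_k^+$ and $\Gamma_k^-$. We evaluate them in three steps.

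\bigskip
\noindent{\bf Step 1: the linear terms.} Let $\psi=\nabla_k\Psi_{\b_k}$. Integration by parts and the residue theorem give $\Res d_k\psi'=\psi(\si_k)+\Res h_k'\psi$. So the part of $Z_1$ involving $\b_k$ is $\nabla_k\Psi_{\b_k}(\si_k)$, as in (\ref{main}).

\bigskip
\noindent{\bf Step 2: the coefficient of $\b_k\cdot\b_l$ for $k<l$.} The function $(1-u_k)/(1-\si_k/\si)$ is holomorphic and invertible on the punctured disk $0<|\si|<|z|/2$, and has winding number zero. So it has a logarithm $\xi_k$ there. For suitable branches,
\begin{equation}\label{WH}
\ell_k^+=\xi_k+\log\Big(1-\frac{\si_k}\si\Big),\qquad
\ell_k^-=\xi_k+\log\Big(1-\frac\si{\si_k}\Big)+\log\frac Y\si-\log\frac{U_k}{\si_k}.
\end{equation}
Therefore
$$
(d_k)_-=\log\frac{Y}{\si-\si_k},\qquad(d_k)_+=\log\frac{\si_k-\si}{U_k}.
$$
It follows that $\Res g'd_k=g(\si_k)-\langle g\rangle$ whenever $g$ is holomorphic on the disk. We also have $\Res\eta_0d_k=\langle(d_k)_+\rangle$, and $\exp\langle\log(x-\si)\rangle=Y(x)$. These give, for $j\ne0$,
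\begin{equation}\label{table}
\begin{gathered}
e^{\Res\eta_jd_k}=\frac{Y(\si_k-jz)}{\Theta_{-j}},\qquad
e^{\Res\eta_0d_k}=\frac{Y(\si_k)}{\bar U_k},\qquad
e^{\Res h_k'd_l}=\frac{U_k(\si_l)\,\bar U_l}{\bar U_k\,Y(\si_l)},\\[1mm]
e^{B_j(d_k,d_l)}=\frac{\Theta_j\,(\si_k-\si_l-jz)}{Y(\si_k-jz)\,Y(\si_l+jz)},\qquad
e^{B_0(d_k,d_l)}=\frac{(\si_k-\si_l)\,\bar U_k}{Y(\si_k)\,U_k(\si_l)}.
\end{gathered}
\end{equation}
Only the last formula requires $k<l$. The coefficient of $\b_k\cdot\b_l$ in $Z_2$ is
$$
\Res d_k(\eta_k+\eta_{-l}-\eta_0-\eta_{k-l})+\Res d_l(\eta_l+\eta_{-k}-\eta_0-\eta_{l-k}-h_k')+V_{kl}(d_k,d_l).
$$
Exponentiate and substitute (\ref{table}). All values of $Y$ and $U_k$ cancel, leaving
$$
\frac{\bar U_k\,\Theta_{l-k}}{\Theta_{-k}\,\Theta_l}\;C_{kl}.
$$
The corresponding factor of $Z_0$ turns this into $C_{kl}$.

\bigskip
\noindent{\bf Step 3: the coefficient of $K\cdot\b_k=\b_k^2$.} Note that $\log R_l$ equals $(\ell_l^+)_-$ outside $\Gamma_l$ and $-(\ell_l^+)_+$ inside. The point $\si_k$ lies inside $\Gamma_l$ exactly when $l\le k$. For $j\neq0$ both $B_j(d_k,\ell_l^+)$ and $-\Res\eta_{-j}\ell_l^+$ contain the term $\langle(\ell_l^+)_-(\si-jz)\rangle$. Cancelling it gives the first identity below. The other two follow in the same way from the formulas for $(d_k)_\pm$:
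\begin{equation}\label{sea}
\begin{aligned}
B_j(d_k,\ell_l^+)+\Res\eta_{-j}\ell_l^+&=-\log R_l(\si_k-jz)&&(j\ne0),\\
B_0(d_k,\ell_l^+)+\Res(\eta_0+h_k')\ell_l^+&=-\log R_l(\si_k)&&(l>k),\\
B_0(\ell_l^+,d_k)+\Res\eta_0\ell_l^+&=-\log R_l(\si_k)&&(l<k).
\end{aligned}
\end{equation}
For $l\ne k$, the terms of $Z_2$ that pair $\b_k$ with $K\ell_l^+$ are the left sides of (\ref{sea}), taken with sign $+$ for $j=k,-l$ and with sign $-$ for $j=0,k-l$. So they give the $l$-th factor of the last product in (\ref{Ak}).

For $l=k$ we use $\ell_k\cdot\ell_k=\g_k^2\,\ell_k^+\ell_k^++\b_k^2\,\ell_k^-\ell_k^-$ and $\g_k^2=K^2-\b_k^2$. The remaining part of the coefficient of $\b_k^2$ is then $T_1+T_2+T_3+T_4$, where
\begin{align*}
T_1&=(B_k+B_{-k})(d_k,\ell_k^+)+\Res(\eta_k+\eta_{-k})\ell_k^+,\\
T_2&=B_0(\ell_k^+,\ell_k^+)-B_0(\ell_k^-,\ell_k^-)-2\Res\eta_0\ell_k^+,\\
T_3&=B_k(d_k,d_k)+\Res(\eta_k+\eta_{-k}-2\eta_0)d_k,\\
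T_4&=\Res\omega_kd_k.
\end{align*}
By (\ref{sea}) and (\ref{table}),
\begin{gather*}
e^{T_1}=\frac1{R_k(\si_k-kz)R_k(\si_k+kz)},\qquad
e^{T_3}=\frac{-kz\,\bar U_k^2}{\Theta_{-k}\,Y(\si_k)^2},\\
e^{T_4}=e^{\frac12\nabla_kf(\si_k)-\frac12\langle\nabla_kf\rangle}\prod_{j=1}^k\frac{Y(\si_k-jz)}{\Theta_{-j}}.
\end{gather*}
To compute $T_2$, write $\xi=\xi_k$ and $y=\log(Y/\si)$, and use (\ref{WH}). We get
\begin{align*}
B_0(\ell_k^+,\ell_k^+)&=B_0(\xi,\xi)+\xi_+(0)-\xi_+(\si_k),\\
B_0(\ell_k^-,\ell_k^-)&=B_0(\xi,\xi)+\xi_+(0)-\langle\xi_+\rangle-\xi_-(\si_k)-y(\si_k)-\Res\ell_k^-\,U_k'/U_k.
\end{align*}
Now $h_k'\ell_k^-$ is the derivative of $\Li(u_k^{-1})$, so it has no residue. Hence
$$
\Res\ell_k^-\,U_k'/U_k=\Res\eta_0\ell_k^-=\langle\xi_+\rangle+\log\big(Y(\si_k)/\bar U_k\big).
$$
Also $\Res\eta_0\ell_k^+=\langle\xi_+\rangle$, $\ e^{\xi(\si_k)}=-\si_ku_k'(\si_k)$, and $e^{-\xi_+(\si_k)}=R_k(\si_k)$. Therefore
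$$
e^{T_2}=-\frac{u_k'(\si_k)\,Y(\si_k)^2\,R_k(\si_k)^2}{\bar U_k}.
$$
Multiply $e^{T_1+T_2+T_3+T_4}$ by the factor $p^{-k/2}e^{-\frac12\langle\nabla_kf\rangle}\Theta_1\cdots\Theta_k$ of $Z_0$ and by the factors with $l\ne k$. Using $\Theta_{-j}=-\Theta_j$ and $\bar U_k=(-p)^k\Theta_{-k}e^{\langle\nabla_kf\rangle}$, we obtain $A_k$, with its last product cut off at $l=r$.

\medskip

For each $r$ the resulting formula for $Z$ is an identity of Laurent series in $p^{1/2}$. Letting $r\to\infty$ in (\ref{defZ}) and summing over the classes $\b_k$ gives (\ref{main}). This completes the proof of the Main Theorem.\qed

\section{Consequences and calculations}

\begin{cor}\label{structure}
\begin{enumerate}
\item[(a)] The genus zero invariants of $S^{[n]}$ vanish unless $\b$ is numerically a sum of basic classes.
\item[(b)] An isometry $H^2(S;\Q)\to H^2(S';\Q)$ that preserves $K$ and the Seiberg-Witten invariants induces a ring isomorphism $H^*(S^{[n]})\to H^*(S'^{[n]})$ that preserves all genus zero invariants.
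\item[(c)] If $S$ is minimal of general type, then (\ref{main}) is the sum over strict partitions
$$
I(t)=e^{t/z+\Phi}\sum_{\lambda_1>\dots>\lambda_s>0}(-1)^{s\chi(\O_S)}q^{|\lambda|K}\prod_ie^{\nabla_{\lambda_i}\Psi_K(\si_{\lambda_i})}\Big(\prod_iA_{\lambda_i}\prod_{i<j}C_{\lambda_j\lambda_i}\Big)^{K^2},
$$
and the genus zero theory of $S^{[n]}$ depends only on $K^2$ and $\chi(\O_S)$.
\item[(d)] If $S$ is minimal elliptic, with fiber class $F$ and multiple fibers of orders $m_i$, then
$$
I(t)=e^{t/z+\Phi}\prod_{k\ge1}\Big((1-x_k)^{\chi(\O_S)-2}\prod_i\frac{1-x_k}{1-x_k^{1/m_i}}\Big),\qquad x_k=q^{kF}e^{\nabla_k\Psi_F(\si_k)}.
$$
\end{enumerate}
\end{cor}

\begin{proof}
The reconstruction in Lemma~\ref{determines} introduces no new Novikov variables, which gives (a). The intersection numbers of the classes $\ch_j(\g)$ are universal polynomials in those of the $\g$, $K$ and $c_2(S)=2+b_2$ \cite{EGL,LQW}. With Poincar\'e duality this gives the ring isomorphism in (b), and it preserves (\ref{main}).

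In (c) the basic classes are $0$ and $K$ \cite{DKO,CK}. The numbers $K^2$ and $\chi(\O_S)$ determine the rank and signature of the unimodular intersection form, hence its isometry class over $\Q$. By Witt's theorem an isometry can be chosen to preserve $K$, so (b) applies. In (d) the basic classes are rational multiples of $F$, so all exponents of $A_k$ and $C_{kl}$ vanish. The bracket is the known series $\sum\SW(\b)x^\b$ \cite{DKO}.
\end{proof}

The space $\bM_{g,0}(M,\b,m)$ has virtual dimension $(2n-3)(1-g)-K\cdot\b$. Suppose that $S$ is minimal and $n\ge2$. This number is then negative if $g\ge2$, or if $g=1$ and $K\cdot\b\ne0$. So the only invariants of $S^{[n]}$ not covered by the Main Theorem have genus one and $K\cdot\b=0$.

\bigskip
\noindent{\bf Remarks on calculations}
\medskip

We end with an example. For $n=2$, Hu, Li and Qin \cite{HLQ} reduced the genus zero theory of the surfaces they consider to a sequence of numbers for $K^2=1$, and computed the first of them. Here is the whole sequence.

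\begin{prop}
Let $S$ be minimal of general type with $K^2=1$. Let $N_d$ be the unpointed genus zero invariant of $S^{[2]}$ in the class with $\b=K$ on which $c_1(\O^{[2]})$ has degree $d$. Then
$$
N_d=(-1)^{\chi(\O_S)}\binom6{d+3}.
$$
\end{prop}

\begin{proof}
Set $t=0$ and write $I=I_0+q^KI_1+\cdots$. Write the small $J$-function, normalized to begin with $1$, as $J_0+q^KJ_1+\cdots$. Put $x_j=-\ch_j(K)$ and $y_j=-\ch_j(\pt)$. The coefficient of $x_2=D_K$ in $\Phi$ is $\sum_k(-p)^k/kz=-\log(1+p)/z$. So $I_0=c(p)\,e^{\tau/z}J_0$, where $c(p)$ is a scalar and $\tau=-\log(1+p)D_K$.

By the Main Theorem and the divisor equation, $zI_1$ is the sum of $c\,e^{\tau/z}(1+p)^{-1}zJ_1$ and a vector in the tangent space $T$ of the cone modulo $q$. The vector $D_\g I_0$ also lies in $T$. Two vectors of $T$, with $z$ replaced by $-z$ in one of them, pair to a polynomial in $z$. Comparing coefficients of $z^{-2}$ gives
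\begin{equation}\label{pairing}
\frac{K\cdot\g}{1+p}\sum_dN_d\,p^{d+1/2}=z^2\int_MD_\g\,\frac{I_1}{I_0}\,J_0(z)J_0(-z).
\end{equation}
The factor $J_0(z)J_0(-z)$ can be dropped. It has only terms of even complex degree, and its term of degree two pairs to zero with $D_\g D_K$ by the divisor equation. Computing on the blow-up of $S\times S$ along the diagonal gives
$$
\int_MD_\g\cdot\big(x_2^3,\ x_2x_3,\ x_4,\ x_2y_2,\ y_3\big)=(K\cdot\g)\,\big(3,\ \tfrac12,\ -\tfrac12,\ 1,\ 0\big).
$$
So we need $\si_1$ and $A_1$ only to first order in $y_2$. Put $a=pz/(1+p)$ and $b=a-z$. Then $\si_1=a-y_2(a^{-1}+b^{-1})$, and
\begin{gather*}
\nabla_1\Psi_K(\si_1)=x_2(a^{-1}-b^{-1})\big(1+y_2(a^{-1}+b^{-1})^2\big)+x_3(a^{-2}-b^{-2})+2x_4(a^{-3}-b^{-3}),\\
zp^{1/2}u_1'(\si_1)Y(\si_1-z)=z(p^{1/2}+p^{-1/2})\big(1-y_2(a^{-2}+a^{-1}b^{-1}+b^{-2})\big).
\end{gather*}
In the last product of (\ref{Ak}), write $R_l=(1-u_l)\exp(-(\ell_l^+)_+)$ outside $\Gamma_l$. The factors $1-u_l$ telescope to $1$, because $u_1(\si_1)=1$. To first order, $(\ell_l^+)_+$ is a constant minus $y_2(-p)^l/(lz(\si-lz))$. After partial fractions the sum over $l$ also telescopes, and the product equals $1+y_2b^{-2}$. Thus
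$$
A_1=z(p^{1/2}+p^{-1/2})\big(1-y_2(a^{-2}+a^{-1}b^{-1})\big).
$$
Substituting $I_1/I_0=(-1)^{\chi(\O_S)}A_1e^{\nabla_1\Psi_K(\si_1)}$, the right side of (\ref{pairing}) becomes
$$
(-1)^{\chi(\O_S)}(K\cdot\g)\,(p^{1/2}+p^{-1/2})\,\frac{z^4}{a^2b^2}=(-1)^{\chi(\O_S)}(K\cdot\g)\,p^{-5/2}(1+p)^5.\qedhere
$$
\end{proof}

The value $N_{-3}=(-1)^{\chi(\O_S)}$ is the one found in \cite{HLQ}. When the canonical curve is smooth it has genus two, and this value counts its hyperelliptic pencil. The exponent $6$ matches the number of Weierstrass points.

The same expansions give a check on the signs. Take $n=1$, and let $E\subset S$ be an exceptional curve, so that $\SW(E)=1$ and $K\cdot E=-1$. Then the coefficient of $q^E$ in $I/I_0$ is
$$
\frac{p^{1/2}}{(1+p)z}+(1+p)\,p^{-1/2}\Big(\frac E{z^2}-\frac{2\,\pt}{z^3}\Big).
$$
The bracket is the contribution of $E$ to the $J$-function of $S$, and the other terms are the mirror map.

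\end{document}
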